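\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\sq}{\hfill$\square$\smallskip}
\newcommand{\rmk}{\smallskip\noindent{\bf Comment.\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[On adelic Galois images of hypersurfaces]
{On adelic Galois images of hypersurfaces}
\author{Claude}
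\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $n\ge 2$ and $d\ge 3$ such that $d$ or $d-1$ is a prime power,
we construct smooth hypersurfaces of dimension $n$ and degree $d$
over a number field whose adelic Galois image is open in that of the
universal family. For all but finitely many primes $\ell$, their
images modulo $\ell$ contain the symplectic group or the commutator
subgroup of the orthogonal group (cubic surfaces excepted). This
settles the existence of Galois generic closed points for all degrees
up to $14$ in every dimension. The main step is to find pencils in
characteristic $p$ whose primitive cohomology is irreducible, or
irreducible up to one character, under a single inertia group. These
inertia groups are then moved to $p$-adic fields.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}

A smooth projective family over a variety $U$, defined over a number
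field $K$, gives a representation $\rho=(\rho_\ell)$ of $\pi_1(U)$ in
the product of the $\ell$-adic cohomology groups of a fiber. A point
$X\in U(K)$ is called {\em Galois generic\,} if the corresponding
image of $G_K=\mathrm{Gal}(\overline{\Q}/K)$ is open in the image of
$\rho$. Hilbert's irreducibility theorem provides points that are
generic for any finite set of primes $\ell$; see \cite{S2}. The
problem is whether there is a closed point that serves all $\ell$
at once. We refer to Cadoret and Kret \cite{CK} for this problem and
its relation to the conjectures on motivic Galois groups.

The answer is positive for elliptic curves by Serre's open image
theorem \cite{S1}. It is also positive for abelian varieties, K3
surfaces and Shimura varieties of abelian type \cite{CK,CM}; here
Faltings' theorems are used. Hui and Larsen proved the maximality of
the Galois images at all large $\ell$ for monodromy groups of type
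$A$ and for abelian and hyperk\"ahler varieties \cite{HL1,HL2}. For
general compatible systems, maximality and residual irreducibility
are known for a set of primes of density one \cite{La,PSW}.

The monodromy of the universal family of hypersurfaces is symplectic
or orthogonal, and in dimension $n\ge 2$ its Hodge structures come
from abelian varieties only for a few cubics and quartics. We know of
no published Galois generic hypersurface of dimension $n\ge2$ and
degree $d\ge 3$ apart from those cases. We construct such
hypersurfaces in every dimension when $d$ or $d-1$ is a prime power.

\subsection{\bf Quintic threefolds via wild inertia}
Let $X$ be a quintic threefold over $K$, so that $H^3$ is symplectic
of rank $204$. Suppose that $H^3(X_{\overline{\Q}},\F_\ell)$ is the
sum of two symplectic Galois modules for infinitely many $\ell$. The
determinants of the summands give no contradiction. Neither does any
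finite set of Frobenius polynomials, since
$Sp_{2a}\times Sp_{204-2a}$ contains a maximal torus and these
polynomials split modulo infinitely many $\ell$. One needs a
noncommutative subgroup of the Galois image that does not depend on
$\ell$.

Consider the following quintic over $\F_5(\!(\tau)\!)$:
\[
x_0^5+x_0^4x_1+x_1^4x_2+x_2^4x_3+x_3^4x_4+\tau x_4^5\,=\,0.
\]
Its $H^3$ is totally wild with Swan conductor $1$, as we will see.
This gives that
\smallskip

{\em
$(I)$ the inertia group acts irreducibly in $H^3$, through a finite
group $J$ that is independent of $\ell\ne5$;

$(II)$ the same representation of $J$ occurs for all quintics in a
nonempty open set over a suitable finite extension of\, $\Q_5$.
}
\smallskip

A quintic over a number field that belongs to this open set at one
place has irreducible $H^3$ modulo every large $\ell$. A transvection
at a second place then leads to the whole symplectic group.

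Prescribing an irreducible local representation in order to control
residual images is the method of Khare, Larsen and Savin \cite{KLS}
for automorphic Galois representations. Transvections were used in a
similar way by Hall \cite{Ha} for abelian varieties. Our task is to
realize suitable local representations by hypersurfaces.

\subsection{\bf The main results}
$(i)$ Proposition \ref{CHAIN} treats any degree $d$ and any prime $p$
dividing $d$. It gives a pencil with Swan conductor $1$, which is
totally wild when $d$ is a power of $p$. The prime $p=2$ is allowed.

$(ii)$ Proposition \ref{HERM} treats $d=q+1$ for a prime power $q$.
Here we use a pencil of Hermitian hypersurfaces. The action of
inertia is irreducible for odd $n$; one character splits off for even
$n$. In the latter case two places are needed.

$(iii)$ Theorem \ref{LOCAL} moves these examples to characteristic
zero. It is based on Lemma \ref{LIFT}, a form of the principle of
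Krasner and Deligne \cite{D3} that local fields of characteristic $p$
are limits of $p$-adic fields.

$(iv)$ Theorem \ref{MAIN} is the main result. If $d$ or $d-1$ is a
prime power, then Galois generic hypersurfaces are Zariski dense, for
every $n\ge2$. This covers $3\le d\le 14$ and $16\le d\le 20$.

$(v)$ We do not solve the problem for the remaining degrees, the
first of which is $15$. Also, our number field depends on $n$ and
$d$; nothing is claimed over $\Q$.

\section{\sc Local representations}

\subsection{\bf Main definitions}
Fix $n\ge 2$ and $d\ge 3$. Cubic surfaces have finite monodromy, so
all of them are Galois generic; {\em we assume that\,}
$(n,d)\ne(2,3)$. Let $U$ be the scheme of smooth hypersurfaces of
degree $d$ in $\PP^{n+1}$. It is the complement of the discriminant
in a projective space over $\Z$.

For a field $F$, a point $X\in U(F)$ and a prime $\ell$ invertible in
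$F$, we set $V_\ell=H^n_{\prim}(X_{\overline F},\Z_\ell)$, with the
Tate twist by $n/2$ when $n$ is even. Its rank is
\begin{align}\label{rank}
N=N_n=(d-1)M_n,\quad\text{where}\quad
M_n=\frac{(d-1)^{n+1}+(-1)^n}{d}.
\end{align}
Note that $N\ge 10$ and $N_n+N_{n-1}=(d-1)^{n+1}$. The Galois group
acts in $V_\ell$ by symplectic similitudes for odd $n$ and by
orthogonal transformations for even $n$.
\smallskip

{\sf Inertial characters.}
Let $F$ be a local field with finite residue field of characteristic
$p$, and let $I$ be its inertia group. By Ochiai's theorem \cite{Oc},
the alternating sum of the traces of $\sigma\in I$ in the $\ell$-adic
cohomology of a smooth projective $F$-variety is an integer
independent of $\ell\neq p$. The nonprimitive cohomology of a
hypersurface is unramified. Therefore
\[
\theta_X(\sigma)=\tr(\sigma\mid V_\ell)
\]
is an integer independent of $\ell\ne p$. By Grothendieck's monodromy
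theorem, $\theta_X$ is a character of a finite quotient $J$ of $I$.
In particular, $|\theta_X|\le N$.

This character describes the composition factors of
$V_\ell\otimes\overline{\Q}_\ell$ under $I$. If $\ell\nmid p|J|$,
then the composition factors of $V_\ell\otimes\overline{\F}_\ell$ are
their reductions. They have the same dimensions, and the
one-dimensional ones have the same orders.

We will need the following three types of characters:
\begin{align*}
&(\alpha):\ \ \theta_X \text{ is irreducible};\\
&(\beta):\ \ \theta_X \text{ has two irreducible constituents, of
degrees } 1 \text{ and } N-1;\\
&(\gamma):\ \ \theta_X \text{ has no constituent } \varepsilon
\text{ of degree one with } \varepsilon^2=1.
\end{align*}

{\sf Sums over finite fields.}
Below $k$ runs through the finite extensions of a fixed, sufficiently
large finite field of characteristic $p$, and $r=|k|$. We fix a
nontrivial additive character of $\F_p$ and denote by $\psi$ its
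composition with the trace from $k$. Thus $\psi(z^p)=\psi(z)$. For a
smooth hypersurface $X$ over $k$,
\begin{align}\label{count}
e(X):=|X(k)|-|\PP^n(k)|=(-1)^n\tr(\Fr_k\mid H^n_{\prim}).
\end{align}

We use the standard theory of slopes (breaks) and Swan conductors;
see \cite{Ka1}, Chapters 1 and 2. Swan conductors are integers.
Hence a representation of $I$ of dimension $b$ is irreducible if all
its slopes equal $a/b$ with $\gcd(a,b)=1$. A lisse sheaf
$\mathcal G$ on $\A^1$ has Euler characteristic
$\chi_c=\operatorname{rank}\mathcal G-\Sw_\infty\mathcal G$. We also
need the following case of stationary phase; see \cite{Lau},
Sections 2.3--2.4, and \cite{Ka2}, Chapter 7.
\smallskip

$(FT)$ {\em Let $\mathcal G$ be lisse on $\A^1$ of rank $b$, with all
slopes at $\infty$ equal to $s>1$. Then
$u\mapsto-\sum_{y\in k}\psi(uy)\tr(\Fr_k\mid\mathcal G_y)$ is the
trace function of a lisse sheaf on $\A^1$ of rank $(s-1)b$, with all
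slopes at $\infty$ equal to $s/(s-1)$. Both sheaves have Swan
conductor $sb$.}

\subsection{\bf Degrees divisible by $p$}

\begin{proposition}\label{CHAIN}
Let $d=qm$, where $q>1$ is a power of $p$ and $p\nmid m$. There exist
a local field $F$ of characteristic $p$ and $X\in U(F)$ such that

(i) the wild part of\, $V_\ell\otimes\overline{\Q}_\ell$ is
irreducible under $I$, of dimension $(d-m)M_n$;

(ii) the trivial character is not a constituent of $\theta_X$.

In particular, $\theta_X$ is of type $(\alpha)$ if $d=q$, and of type
$(\gamma)$ if $p=2$.
\end{proposition}

{\em Proof.} Set
$C_j(y_0,\ldots,y_j)=\sum_{i<j}y_i^{d-1}y_{i+1}+y_j^d$ and consider
the pencil
\[
X_t:\quad t\,x_0^d+C_{n+1}(x_0,\ldots,x_{n+1})=0.
\]
In characteristic $p$, the derivative of the left-hand side with
respect to $x_{n+1}$ is $x_n^{d-1}$. That with respect to $x_i$ is
$x_{i-1}^{d-1}-x_i^{d-2}x_{i+1}$ for $1\le i\le n$. Their only common
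zero is $(0:\cdots:0:1)$, which is not in $X_t$. Thus every $X_t$ is
smooth, and the groups $H^n_{\prim}(X_t)$ form a lisse sheaf $\cV$ on
$\A^1$, pure of weight $n$. For the same reason the hypersurface
$Y=\{C_n=0\}\subset\PP^n$ is smooth. Separating the points with
$x_0=0$, we obtain
\begin{align}\label{fiber}
|X_t(k)|=|Y(k)|+|\{y\in k^{n+1}:\ t=-y_0-C_n(y)\}|.
\end{align}

{\sf The Swan conductor.}
Summation of (\ref{fiber}) over $t$ gives
$\sum_t e(X_t)=r\,e(Y)$. Set $H^i_c=H^i_c(\A^1_{\overline k},\cV)$.
By (\ref{count}) and the trace formula,
\[
\tr(\Fr_k\mid H^1_c)-\tr(\Fr_k\mid H^2_c)
=r\,\tr(\Fr_k\mid H^{n-1}_{\prim}(Y))\quad\text{for all } k.
\]
By \cite{D2}, $H^2_c$ is pure of weight $n+2$, the weights of $H^1_c$
are at most $n+1$, and the right-hand side is pure of weight $n+1$.
Therefore $H^2_c=0$, and $H^1_c$ is pure of weight $n+1$ and of
dimension $N_{n-1}$. The formula for $\chi_c$ gives
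\[
B:=\Sw_\infty\cV=N_n+N_{n-1}=(d-1)^{n+1}.
\]
The sheaf $\cV$ is geometrically self-dual and $H^2_c=0$, so it has
no nonzero global sections over $\overline k$. Hence $\cV^{I_\infty}$
embeds in $H^1_c$. Its weights are at most $n$ by \cite{D2}, (1.8.1).
Thus $\cV^{I_\infty}=0$.
\smallskip

{\sf Descent.}
Define integers by $e_0=0$ and $e_{i+1}=1-(d-1)e_i$. Then
$de_i-1=-(1-d)^i$. Substituting $t^{e_i}x_i$ for $x_i$ and dividing
by $t$, we transform the equation of $X_t$ into
\begin{align}\label{descended}
x_0^d+\sum_{i=0}^{n}x_i^{d-1}x_{i+1}+\tau\,x_{n+1}^d=0,
\quad\text{where}\quad \tau=t^{(-1)^nB}.
\end{align}
Let $X$ be this hypersurface over $F=\F_p(\!(t^{-B})\!)$. The
extension $\F_p(\!(t^{-1})\!)/F$ is totally and tamely ramified of
degree $B$. So the Swan conductor of $X$ over $F$ is $1$, and the
wild part is irreducible. The tame quotient of $I$ is procyclic. A
trivial constituent would therefore give an invariant vector, which
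is impossible since $\cV^{I_\infty}=0$. This proves $(ii)$.
\smallskip

{\sf The dimension of the wild part.}
Denote it by $w$. At $\infty$, the sheaf $\cV$ has $w$ slopes equal
to $B/w>1$ and $N-w$ slopes equal to $0$. Hence
$\cV\otimes\cL_{\psi(-t)}$ is totally wild with Swan conductor
$B+N-w$. Its cohomology with compact support is concentrated in
degree $1$ and has dimension $B-w$. By (\ref{fiber}), the trace of
$\Fr_k$ there is $\pm T_n(1)$, with a sign independent of $k$, where
\[
T_j(u)=\sum_{y\in k^{j+1}}\psi\bigl(uy_0+C_j(y)\bigr).
\]
These sums satisfy
\[
T_0(u)=\sum_{y\in k}\psi(uy+y^m),\qquad
T_j(u)=\sum_{y\in k}\psi(uy)\,T_{j-1}(y^{d-1}).
\]

Let $b_0=m-1$ and $b_j=m(d-1)^j-b_{j-1}$. We claim that for $j\ge1$
the function $\pm T_j$ is the trace function of a lisse sheaf on
$\A^1$ of rank $b_j$ and Swan conductor $m(d-1)^j$, whose slopes
coincide and are at least $1$.

If $m>1$, this holds already for $j=0$ by $(FT)$. If $m=1$, then
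$T_1(u)=r\sum_{y^{d-1}=-1}\psi(uy)$, and it holds for $j=1$. The
pullback by $y\mapsto y^{d-1}$ multiplies the slopes by $d-1\ge2$, so
$(FT)$ gives the induction step.

We obtain $B-w=b_n=mM_n-(-1)^n$. Since $B=dM_n-(-1)^n$, this gives
$w=(d-m)M_n$, which is $(i)$.

Finally, $w=N$ for $m=1$. One always has $w>1$, and tame characters
have odd order for $p=2$. This gives the last assertion. \sq

\rmk For $d=q$, the pencil (\ref{descended}) gives a sheaf on
$\mathbb G_m$ that is tame at one end and totally wild with Swan
conductor $1$ at the other. Such sheaves are the Kloosterman sheaves
of \cite{Ka1}, basic examples of rigid local systems. The recursion
for $T_j$ is a construction of the kind used by Katz for these
systems, alternating power maps and Fourier transforms.

\subsection{\bf Degrees $q+1$}

\begin{proposition}\label{HERM}
Let $d=q+1$, where $q$ is a power of $p$. There exist a local field
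$F$ of characteristic $p$ and $X\in U(F)$ such that $\theta_X$ is of
type $(\alpha)$ for odd $n$ and of type $(\beta)$ for even $n$.
\end{proposition}

{\em Proof.} Let $X_{\tau,t}$ be the zero locus of
\[
\Phi=\sum_{i=0}^{n}x_ix_{i+1}^q+\tau\,x_{n+1}x_0^q+t\,x_{n+1}^{d}.
\]
The partial derivatives are $x_1^q,\ldots,x_{n+1}^q$ and
$\tau x_0^q+tx_{n+1}^q$, so $X_{\tau,t}$ is smooth for $\tau\neq0$.
Counting the points of the affine cone gives
\[
e(X_{\tau,t})=\frac1{r(r-1)}\sum_{\lambda\in k^*}\
\sum_{x_0,\ldots,x_{n+1}\in k}\psi(\lambda\Phi).
\]
For $1\le i\le n$, the factor of $\psi(\lambda\Phi)$ that involves
$x_i$ is
\[
\psi\bigl(\lambda x_{i-1}x_i^q+\lambda x_ix_{i+1}^q\bigr)=
\psi\bigl(x_i^q(\lambda x_{i-1}+\lambda^qx_{i+1}^{q^2})\bigr).
\]
Its sum over $x_i$ equals $r$ if $x_{i-1}=\phi(x_{i+1})$, where
$\phi(x)=-\lambda^{q-1}x^{q^2}$, and vanishes otherwise. Similarly,
the sum over $x_0$ imposes the relation $\tau x_{n+1}=\phi(x_1)$.

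Set $x=x_{n+1}$ and $u=\lambda x^d$. Every $u\in k$ comes from
exactly $r-1$ pairs $(\lambda,x)$. One has $\phi(x)=-xu^{q-1}$ and
$\lambda\phi(x)^d=u^{q^2}$. So the iterates of $\phi$ are
\begin{align}\label{iter}
\phi^h(x)=(-1)^h\,x\,u^{(q^{2h}-1)/d}.
\end{align}

{\sf Odd $n$.} Let $n+1=2h$; then $N=q(q^{2h}-1)/d$. We sum over
$x_1,x_3,\ldots,x_n$. This expresses the remaining variables in terms
of $x$; in particular, $x_0=\phi^h(x)$. By (\ref{iter}),
\[
e(X_{1,t})=r^{h-1}\sum_{u\in k}\psi\bigl((-1)^hu^{N+1}+tu\bigr).
\]
Here $p\nmid N+1$. By $(FT)$ and the Chebotarev theorem, all $N$
slopes of the pencil $X_{1,t}$ at $t=\infty$ equal $(N+1)/N$. Thus
inertia acts irreducibly there.
\smallskip

{\sf Even $n$.} Let $n+2=2h$; then $N-1=(q^{2h}-1)/d$. We sum over
$x_0,x_2,\ldots,x_n$, which results in the condition
$\tau x=\phi^h(x)$. By (\ref{iter}),
\[
e(X_{\tau,1})=r^{h-1}\Bigl(1+\sum_{u^{N-1}=(-1)^h\tau}\psi(u)\Bigr).
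\]
Up to semisimplification, the sheaf of the pencil $X_{\tau,1}$ is
therefore geometrically the sum of the constant sheaf and the direct
image of $\cL_\psi$ under $u\mapsto(-1)^hu^{N-1}$. This map is tame.
So the direct image has all its $N-1$ slopes at $\tau=\infty$ equal
to $1/(N-1)$, and it is irreducible under inertia. \sq

\rmk The sums for odd $n$ are among those related by Katz and Tiep to
the Weil representations of finite unitary groups \cite{KT}. This
agrees with the fact that all $X_{\tau,t}$ are forms of the Hermitian
hypersurface. Only the slopes are needed here.

\subsection{\bf Passage to characteristic zero}

\begin{lemma}\label{LIFT}
Let $Z\to U_{\Z_p}$ be a torsor under a finite group. Let
$F=k(\!(t)\!)$ for a finite field $k$ of characteristic $p$, let
$x\in U(F)$, and let $J$ be the image of the inertia group of $F$
defined by the fiber $Z_x$. Then there exist a finite extension
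$E/\Q_p$ and $y\in U(E)$ such that the image of the inertia group of
$E$ defined by $Z_y$ is conjugate to $J$.
\end{lemma}

{\em Proof.} After enlarging $k$, the image of the whole Galois group
of $F$ is $J$. So $Z_x$ contains a $J$-torsor
$\Spec F[T]/(\overline P)$, where $\overline P$ is a separable
Eisenstein polynomial.

Let $A=W(k)[[t]]$, and let $O$ be the localization of $A$ at the
prime ideal $pA$. It is a discrete valuation ring with residue field
$F$. Lift $\overline P$ to a monic $P\in A[T]$ whose lower
coefficients are in $tA$ and whose constant term is in $tA^*$. Lift
$x$ to $\tilde x\in U(O)$; this is possible because $U$ is open in a
projective space.

Finite \'etale schemes over the henselization of $O$ are equivalent
to those over $F$. Hence, over this henselization, $\{P=0\}$ embeds
in $\tilde x^*Z$ as a $J$-torsor. The embedding is defined over an
\'etale neighborhood, which can be taken in the standard form
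$(O[Y]/(h))[1/g]$. Here $g,h\in O[Y]$, and there is $y_0\in O$ such
that
\[
h(y_0)\in pO,\qquad h'(y_0)\in O^*,\qquad g(y_0)\in O^*.
\]
All these data are defined over $A[1/f]$ for some
$f\in A\setminus pA$.

Let $E=W(k)[1/p](\pi)$, where $\pi^e=p$. Normalize its valuation by
$\nu(\pi)=1$ and specialize $t\mapsto\pi$. For $a\in A\setminus pA$
and large $e$, the valuation of $a(\pi)$ equals the order in $t$ of
$a$ modulo $p$. So any given element of $O$ can be specialized for
large $e$, and its valuation is bounded below as $e\to\infty$. This
valuation is bounded for elements of $O^*$ and tends to $\infty$ for
elements of $pO$.

The Newton polygon of the specialization of $h(y_0+Y)$ now shows
that, for large $e$, the specialized $h$ has a root $y_e\in E$ with
$\nu(y_e-y_0(\pi))\to\infty$. Then $g(y_e)\ne0$ for large $e$. Thus
the specialization extends to the \'etale neighborhood.

Set $y=\tilde x(\pi)$. The fiber $Z_y$ contains the $J$-torsor
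$\Spec E[T]/(P(\pi,T))$. The polynomial $P(\pi,T)$ is Eisenstein, so
this torsor is a totally ramified field extension. \sq

\begin{theorem}\label{LOCAL}
Assume that $d$ or $d-1$ is a prime power.

(i) If $d$ is a prime power or $n$ is odd, then there exist a
$p$-adic field $E$ and a nonempty open subset of $U(E)$ on which
$\theta_X$ is of type $(\alpha)$.

(ii) Otherwise, there exist such a field and such an open subset for
each of the types $(\beta)$ and $(\gamma)$.
\end{theorem}

{\em Proof.} Propositions \ref{CHAIN} and \ref{HERM} give points of
the required types in positive characteristic, except for $(\gamma)$
when $d$ is odd. In that case take
$tx_0^d+x_1^d+\cdots+x_{n+1}^d=0$ over $\F_p(\!(t)\!)$ with
$p\nmid d$. Inertia acts through a surjection onto the group $\mu_d$
that rescales $x_0$ in the Fermat hypersurface. The quotient by
$\mu_d$ is $\PP^n$, so there are no invariants in the primitive
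cohomology. All constituents are thus nontrivial characters of odd
order.

Let $x$ be one of these points and $p$ the characteristic. Pick a
prime $\ell>2N$ not dividing $pd$, and let $Z$ be the torsor of bases
of $V_\ell/\ell V_\ell$. For any point $X$ over a local field of
residue characteristic $p$, the value $\theta_X(\sigma)$ is the
unique integer in $[-N,N]$ congruent to the trace of $\sigma$ in
$V_\ell/\ell V_\ell$. So $\theta_X$ is a character of the image of
inertia in $GL_N(\F_\ell)$, and this subgroup determines it.

Therefore the point $y\in U(E)$ from Lemma \ref{LIFT} has the same
type as $x$. By Krasner's lemma, the torsor $Z_X$ is isomorphic to
$Z_y$ for all $X\in U(E)$ close to $y$. These $X$ have the same type
too. \sq

\section{\sc The adelic image}

Let $S$ be the group $Sp(V_\ell)$ for odd $n$ and $SO(V_\ell)$ for
even $n$, and let $\fs$ be its Lie algebra. For $\ell\nmid 2d$, the
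pairing in $V_\ell$ is perfect. We then denote by $S(\F_\ell)^+$ the
subgroup of $S(\F_\ell)$ generated by its unipotent elements. It is
the perfect group $Sp_N(\F_\ell)$ or $\Omega_N(\F_\ell)$. Its
preimage in $S(\Z_\ell)$ will be $S(\Z_\ell)^+$.

The Zariski closure of the geometric monodromy group of the universal
family contains $S$; see \cite{D2}, Section 4.4, and \cite{Be}. Since
$\fs$ is simple, the $\ell$-adic closure of this group contains an
open subgroup of $S(\Q_\ell)$.

\subsection{\bf Two lemmas}
Both are essentially known. The first follows Steinberg's argument
for exterior powers of reflection representations (see \cite{CIK},
Section 9). The second follows Serre's use of tame inertia in
\cite{S1}. A set of vectors will be called {\em connected\,} if the
graph joining its non-orthogonal pairs is connected.

\begin{lemma}\label{WEDGE}
Let $V$ be a nondegenerate quadratic space of dimension $N$ over a
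field of characteristic $0$ or greater than $2N$. Let $R$ be
generated by the reflections in a connected set $\Delta$ of
non-isotropic vectors spanning $V$. Then $\Lambda^2V$ is an
irreducible $R$-module.
\end{lemma}

{\em Proof.} We may assume that the field is algebraically closed. A
nonzero $R$-stable subspace of $V$ contains one vector of $\Delta$
and then all of them. So $V$ is irreducible, and $\Lambda^2V$ is
semisimple by the theorems of Chevalley and Serre \cite{S4}. It
remains to check that any $R$-endomorphism $a$ of $\Lambda^2V$ is
scalar.

Choose a connected basis $\delta_1,\ldots,\delta_N$ in $\Delta$, and
let $s_i$ be the corresponding reflections. The image of $s_i-1$ in
$\Lambda^2V$ is $\delta_i\wedge V$. Hence $a$ preserves the
intersection of $\delta_i\wedge V$ and $\delta_j\wedge V$, and it
multiplies $\delta_i\wedge\delta_j$ by a scalar $a_{ij}=a_{ji}$. For
distinct $i,j,l$, the vector $(s_l-1)(\delta_i\wedge\delta_j)$ is a
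nonzero multiple of
\[
\langle\delta_i,\delta_l\rangle\,\delta_l\wedge\delta_j+
\langle\delta_j,\delta_l\rangle\,\delta_i\wedge\delta_l.
\]
So $a_{ij}=a_{lj}$ whenever $i$ and $l$ are adjacent. Such moves link
any two unordered pairs of vertices of a connected graph. \sq

\begin{lemma}\label{TAME}
Let $X\in U(K)$ for a number field $K$, and let $\ell$ be
sufficiently large. Assume that $G_K$ permutes the summands of a
decomposition $V_\ell/\ell V_\ell=V^1\oplus\cdots\oplus V^c$ into
nonzero subspaces. Then this permutation action is unramified at the
places over $\ell$.
\end{lemma}

{\em Proof.} We may assume that $\ell$ is unramified in $K$, that $X$
has good reduction over $\ell$, and that $\ell>\max(d,\,nN+1)$. Let
$I$ be an inertia group over $\ell$. We use Serre's conjecture on
tame inertia, proved in \cite{Ca}; the unramified case needed here
goes back to Fontaine, Laffaille and Messing. It states that the
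characters of $I$ in the semisimplification of the dual of
$H^n(X_{\overline{\Q}},\overline{\F}_\ell)$ have the form
\[
\omega_h^{\,i_0+i_1\ell+\cdots+i_{h-1}\ell^{h-1}},\qquad
0\le i_j\le n.
\]
Here $\omega_h$ is a fundamental character, of order $\ell^h-1$. We
can use the same $h$ for all of them.

Wild inertia fixes every $V^i$, since $\ell>N\ge c$. An $I$-orbit of
length $c'$ therefore gives a summand induced from a normal subgroup
of $I$ with cyclic quotient of order $c'$. This summand does not
change under the twist by a character $\varepsilon$ of order $c'$.
Hence $\varepsilon$ is a ratio of two characters as above, that is,
$\varepsilon=\omega_h^{\,b}$ with $|b|\le n(\ell^h-1)/(\ell-1)$. Now
$\ell^h-1$ divides $c'b$, while $|c'b|<\ell^h-1$. So $b=0$ and
$c'=1$. \sq

\subsection{\bf Main Theorem}
For $X\in U(K)$, let $\Gamma_\ell$ be the image of $G_K$ in
$GL(V_\ell)$. Thin sets are understood in the sense of \cite{S3}.

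\begin{theorem}\label{MAIN}
Let $n\ge2$, $d\ge3$ and $(n,d)\neq(2,3)$. Assume that $d$ or $d-1$
is a prime power. Then there exist a number field $K$, a finite set
$\Sigma$ of its finite places, a nonempty open subset
$\,\cU\subset\prod_{v\in\Sigma}U(K_v)$ and a thin set
$\Theta\subset U(K)$ such that the following holds for every
$X\in U(K)\cap\,\cU$ outside $\Theta$.

(i) For every prime $\ell$, the group $\Gamma_\ell$ contains an open
subgroup of $S(\Q_\ell)$.

(ii) For all but finitely many $\ell$, it contains $S(\Z_\ell)^+$.

(iii) The image of $G_K$ in $\prod_\ell GL(V_\ell)$ is open in the
image of $\pi_1(U_K)$, that is, $X$ is Galois generic.

These hypersurfaces $X$ are Zariski dense in $U_K$.
\end{theorem}

{\em Proof.}
{\sf The choice of $X$.}
Take a number field $K$ that has the one or two fields of Theorem
\ref{LOCAL} as its completions at distinct places. At these places we
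impose the open conditions from that theorem.

We add one more place $w$. Take a hypersurface over $\Q$ whose only
singularity is a node; it is a smooth point of the discriminant.
Choose $w$, of residue characteristic $p_w$, such that the
discriminant is smooth over $\Z$ at the reduction $z$ of this point.
We require that $X$ reduce to $z$ and that its discriminant have
valuation $1$ at $w$. This is a nonempty open condition.

Consider the complement of the discriminant in the strict
henselization at $z$. By Abhyankar's lemma (\cite{SGA}, XIII,
Section 5), its fundamental group is procyclic. It is the image of
the inertia group at the generic point of the discriminant, and also
the image of the inertia group at $w$. The Picard--Lefschetz formula
then shows that $\Gamma_\ell$ contains a transformation
\begin{align}\label{PL}
s_\delta:\ x\mapsto x+b\,\langle x,\delta\rangle\,\delta,
\qquad b\in\Z_\ell^*,
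\end{align}
for every $\ell\ne p_w$. It is a transvection for odd $n$ and a
reflection for even $n$. The vector $\delta$ corresponds to a complex
vanishing cycle. These cycles are conjugate up to sign and span the
rational primitive cohomology. So $\delta$ is nonzero, and it is
nonzero modulo all large $\ell$.

This defines $\Sigma$ and $\cU$. Let $\Sigma_0$ be the set of residue
characteristics of the places in $\Sigma$. By \cite{S2}, Section
10.6, there is a thin set $\Theta$ outside which $\Gamma_\ell$ is the
whole image of $\pi_1(U_K)$ for all $\ell\in\Sigma_0$. The complement
of any thin set is dense in $\prod_{v\in\Sigma}U(K_v)$, by weak
approximation and \cite{S3}, Theorem 3.5.3. Since proper closed
subsets are thin, this gives the Zariski density.

We now fix $X\in U(K)\cap\,\cU$ outside $\Theta$. Claim $(i)$ holds
for $\ell\in\Sigma_0$; fix one such prime $\ell_0$. The
characteristic polynomial of $\Fr_v$ in $V_\ell$ is rational and
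independent of $\ell$ for the places $v\nmid\ell$ of good reduction
\cite{D1}.

Let $\ell\notin\Sigma_0$. We treat two cases together: either
$V=V_\ell\otimes\Q_\ell$, or $V=V_\ell/\ell V_\ell$ with $\ell$
sufficiently large in terms of $X$. Let $\Gamma$ be the image of
$G_K$ in $GL(V)$.
\smallskip

{\sf Irreducibility.}
The module $V$ is absolutely irreducible. This is immediate if there
is a place of type $(\alpha)$. Otherwise $n$ is even. If $V$ were
reducible over the algebraic closure, the place of type $(\beta)$
would force its composition factors to be a character $\varepsilon$
and a module of dimension $N-1$. Since $V$ is self-dual,
$\varepsilon^2=1$. This is excluded by the place of type $(\gamma)$.
\smallskip

{\sf Connectedness.}
The orbit $\Delta=\Gamma\delta$ spans $V$. The spans
$V^1,\ldots,V^c$ of its connected components are pairwise orthogonal,
so $V$ is their direct sum. We obtain a transitive action
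$\varphi:G_K\to\mathbf S_c$ with $c\le N$. Let us show that $c=1$.

Consider any continuous transitive action $\varphi$ of degree $c>1$.
There is $\sigma\in G_K$ such that $\varphi(\sigma)$ has no fixed
points. The Zariski closure of the image of $\ker\varphi$ in
$GL(V_{\ell_0})$ contains $S$, and $S$ spans the matrix algebra.
Therefore the trace in $V_{\ell_0}$ is not identically zero on
$\sigma\ker\varphi$. By the Chebotarev theorem, there are infinitely
many places $v$ such that $\varphi(\Fr_v)$ has no fixed points and
the rational number $a_v=\tr\Fr_v$ is nonzero.

If $\varphi$ comes from a decomposition of $V$, then such $\Fr_v$ has
trace zero in $V$. In characteristic $0$ this is a contradiction. In
characteristic $\ell$, Lemma \ref{TAME} shows that $\varphi$ is
unramified outside the places of bad reduction of $X$. By Hermite's
theorem, there are finitely many such $\varphi$. We fix one $v$ for
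each of them. Then $\ell$ lies under one of these places or divides
the numerator of one of these $a_v$, which is impossible for large
$\ell$.

Thus $\Delta$ is connected. In particular, the subgroup
$R\subset\Gamma$ generated by the conjugates of $s_\delta$ acts
irreducibly in $V$.
\smallskip

{\sf Odd $n$.}
An irreducible subgroup of $Sp_N(\F_\ell)$ generated by transvections
is the whole group for odd $\ell$; see \cite{Mc}. A Lie subalgebra of
$\mathfrak{sp}_N(\Q_\ell)$ that acts irreducibly and is generated by
operators $x\mapsto\langle x,\delta'\rangle\delta'$ is the whole
algebra; see \cite{D1}, Lemma 5.11. So $\Gamma\supset S(\F_\ell)$ in
characteristic $\ell$, and $(i)$ holds.
\smallskip

{\sf Even $n$.}
By Lemma \ref{WEDGE}, $\fs\simeq\Lambda^2V$ is an irreducible
$\Gamma$-module. There are infinitely many $v$ such that $\Fr_v$ has
an eigenvalue that is not a root of unity. Indeed, otherwise only
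finitely many characteristic polynomials would occur in
$\Gamma_{\ell_0}$, whose Zariski closure contains $S$. Hence in
characteristic $0$ the Lie algebra of $\Gamma$ is a nonzero submodule
of $\fs$. This gives $(i)$.

In characteristic $\ell$, let us first show that $\ell$ divides
$|\Gamma|$. If not, Jordan's theorem gives an abelian normal subgroup
$A\subset\Gamma$ whose index divides a number $j$ depending only on
$N$. Fix $v$ as above, and let $g\in A$ be the image of
$\Fr_v^{\,j}$. For large $\ell$ one has $g^2\neq1$. The invariants of
$A$ in $\fs$ form a $\Gamma$-submodule containing $g-g^{-1}\ne0$. So
$g$ commutes with $\fs$ and $g=\pm1$, a contradiction.

We now apply Nori's Theorem B from \cite{No}. Let $\widetilde\Gamma$
be the algebraic group generated by the one-parameter groups
$\exp(t\log\gamma)$ for the elements $\gamma\in\Gamma$ of order
$\ell$. For $\ell$ large in terms of $N$, the theorem states that the
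elements of order $\ell$ in $\Gamma$ and those in
$\widetilde\Gamma(\F_\ell)$ generate the same group. The Lie algebra
of $\widetilde\Gamma$ is a nonzero $\Gamma$-submodule of $\fs$.
Therefore $\widetilde\Gamma=S$ and $\Gamma\supset S(\F_\ell)^+$.
\smallskip

{\sf Lifting to $\Z_\ell$.}
Let $n$ be arbitrary and $\ell$ large. The closure $\Gamma'_\ell$ of
the commutator subgroup of $\Gamma_\ell$ lies in $S(\Z_\ell)$, and
its reduction contains $S(\F_\ell)^+$. Take $u\in\Gamma_\ell'$ whose
reduction $\bar u$ is unipotent and nontrivial. For $\ell>2N$, the
binomial formula gives
$u^\ell\equiv1+\ell\log\bar u\pmod{\ell^2}$. The module
$\fs(\F_\ell)$ is irreducible under $S(\F_\ell)^+$. So $\Gamma'_\ell$
contains the kernel of $S(\Z_\ell)\to S(\F_\ell)$ modulo $\ell^2$.
Taking $\ell$th powers repeatedly, we see that it contains the whole
kernel. This proves $(ii)$.
\smallskip

{\sf All primes together.}
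By Serre's independence theorem \cite{S5}, there is a finite
extension $K'/K$ such that the image of $G_{K'}$ in
$\prod_\ell GL(V_\ell)$ is the product of its images in the factors.
The group $S(\Z_\ell)^+$ is generated by pro-$\ell$ subgroups, so it
has no proper open subgroups of index less than $\ell$. By $(i)$ and
$(ii)$, the image of $G_K$ therefore contains $\prod_\ell H_\ell$,
where each $H_\ell$ is open in $S(\Q_\ell)$ and $H_\ell=S(\Z_\ell)^+$
for almost all $\ell$.

The topological monodromy group of $U(\mathbb C)$ is finitely
generated. For even $n$, the determinant and the rational spinor norm
are thus trivial on a subgroup of finite index. Hence, for either
parity, a subgroup of finite index lies in $S(\Z_\ell)^+$ for almost
all $\ell$. A smaller subgroup of finite index lies in
$\prod_\ell H_\ell$. So the image of $G_K$ contains an open subgroup
of the image of $\pi_1(U_{\overline{\Q}})$. The point $X$ splits
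$\pi_1(U_K)$ as $\pi_1(U_{\overline{\Q}})\rtimes G_K$, and $(iii)$
follows. \sq

\subsection{\bf Concluding remarks}
$(a)$ The assumption on $d$ was used only through Theorem
\ref{LOCAL}. Thus Theorem \ref{MAIN} holds for any pair $(n,d)$ that
admits one hypersurface of type $(\alpha)$ over a local field, of any
characteristic.

$(b)$ For arbitrary $d=qm$ as in Proposition \ref{CHAIN}, the same
passage to characteristic zero gives hypersurfaces over number fields
for which $V_\ell/\ell V_\ell$ has an absolutely irreducible
constituent of dimension at least $N(d-m)/(d-1)$ for all large
$\ell$. We do not know how to exclude the remaining constituents in
general, for instance when $d=15$.

$(c)$ Lemma \ref{LIFT} produces highly ramified $p$-adic fields,
which is why $K$ is not prescribed. If the open sets of Theorem
\ref{LOCAL} can be found over the completions of a given number
field, then the proof of Theorem \ref{MAIN} applies to that field
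without change.

\begin{thebibliography}{PSW}

\bibitem[Be]{Be} A.~Beauville,
{\em Le groupe de monodromie des familles universelles
d'hypersurfaces et d'intersections compl\`etes},
Lecture Notes in Math. 1194, Springer (1986), 8--18.

\bibitem[CK]{CK} A.~Cadoret and A.~Kret,
{\em Galois-generic points on Shimura varieties},
Algebra Number Theory 10 (2016), 1893--1934.

\bibitem[CM]{CM} A.~Cadoret and B.~Moonen,
{\em Integral and adelic aspects of the Mumford--Tate conjecture},
J. Inst. Math. Jussieu 19 (2020), 869--890.

\bibitem[Ca]{Ca} X.~Caruso,
{\em Conjecture de l'inertie mod\'er\'ee de Serre},
Invent. Math. 171 (2008), 629--699.

\bibitem[CIK]{CIK} C.~Curtis, N.~Iwahori and R.~Kilmoyer,
{\em Hecke algebras and characters of parabolic type of finite groups
with $(B,N)$-pairs}, Publ. Math. IH\'ES 40 (1971), 81--116.

\bibitem[D1]{D1} P.~Deligne,
{\em La conjecture de Weil, I},
Publ. Math. IH\'ES 43 (1974), 273--307.

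\bibitem[D2]{D2} P.~Deligne,
{\em La conjecture de Weil, II},
Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[D3]{D3} P.~Deligne,
{\em Les corps locaux de caract\'eristique $p$, limites de corps
locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes
r\'eductifs sur un corps local, Hermann (1984), 119--157.

\bibitem[Ha]{Ha} C.~Hall,
{\em An open-image theorem for a general class of abelian varieties},
with an appendix by E.~Kowalski,
Bull. Lond. Math. Soc. 43 (2011), 703--711.

\bibitem[HL1]{HL1} C.~Y.~Hui and M.~Larsen,
{\em Type A images of Galois representations and maximality},
Math. Z. 284 (2016), 989--1003.

\bibitem[HL2]{HL2} C.~Y.~Hui and M.~Larsen,
{\em Maximality of Galois actions for abelian and hyper-K\"ahler
varieties}, Duke Math. J. 169 (2020), 1163--1207.

\bibitem[Ka1]{Ka1} N.~Katz,
{\em Gauss sums, Kloosterman sums, and monodromy groups},
Ann. of Math. Studies 116, Princeton Univ. Press (1988).

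\bibitem[Ka2]{Ka2} N.~Katz,
{\em Exponential sums and differential equations},
Ann. of Math. Studies 124, Princeton Univ. Press (1990).

\bibitem[KT]{KT} N.~Katz and P.~H.~Tiep,
{\em Local systems and finite unitary and symplectic groups},
Adv. Math. 358 (2019), 106859.

\bibitem[KLS]{KLS} C.~Khare, M.~Larsen and G.~Savin,
{\em Functoriality and the inverse Galois problem},
Compos. Math. 144 (2008), 541--564.

\bibitem[La]{La} M.~Larsen,
{\em Maximality of Galois actions for compatible systems},
Duke Math. J. 80 (1995), 601--630.

\bibitem[Lau]{Lau} G.~Laumon,
{\em Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil},
Publ. Math. IH\'ES 65 (1987), 131--210.

\bibitem[Mc]{Mc} J.~McLaughlin,
{\em Some groups generated by transvections},
Arch. Math. 18 (1967), 364--368.

\bibitem[No]{No} M.~Nori,
{\em On subgroups of $GL_n(\F_p)$},
Invent. Math. 88 (1987), 257--275.

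\bibitem[Oc]{Oc} T.~Ochiai,
{\em $l$-independence of the trace of monodromy},
Math. Ann. 315 (1999), 321--340.

\bibitem[PSW]{PSW} S.~Patrikis, A.~Snowden and A.~Wiles,
{\em Residual irreducibility of compatible systems},
Int. Math. Res. Not. (2018), 571--587.

\bibitem[S1]{S1} J.-P.~Serre,
{\em Propri\'et\'es galoisiennes des points d'ordre fini des courbes
elliptiques}, Invent. Math. 15 (1972), 259--331.

\bibitem[S2]{S2} J.-P.~Serre,
{\em Lectures on the Mordell--Weil theorem}, Vieweg (1989).

\bibitem[S3]{S3} J.-P.~Serre,
{\em Topics in Galois theory}, Jones and Bartlett (1992).

\bibitem[S4]{S4} J.-P.~Serre,
{\em Sur la semi-simplicit\'e des produits tensoriels de
repr\'esentations de groupes}, Invent. Math. 116 (1994), 513--530.

\bibitem[S5]{S5} J.-P.~Serre,
{\em Un crit\`ere d'ind\'ependance pour une famille de
repr\'esentations $\ell$-adiques},
Comment. Math. Helv. 88 (2013), 541--554.

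\bibitem[SGA]{SGA} A.~Grothendieck,
{\em Rev\^etements \'etales et groupe fondamental (SGA 1)},
Lecture Notes in Math. 224, Springer (1971).

\end{thebibliography}

\end{document}
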